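# The power of an invariant order: collapse on bounded degree and failure of Hanf locality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two long-standing questions about order-invariant first-order logic. On every class of finite structures of bounded degree, it has exactly the expressive power of first-order logic. On arbitrary finite structures, it is not Hanf-local. We also show that, on a subgraph-closed class of graphs, order-invariant MSO equals counting MSO if and only if the class excludes a topological minor.

## 1. Introduction

All structures are finite and have finite relational signatures. A sentence using an extra symbol $<$ is *order-invariant on a class* $\mathcal C$ if, in each member of $\mathcal C$, its truth value is the same for all linear orders. It is *order-invariant* if this holds in all finite structures.

Gurevich showed that order-invariant FO is stronger than FO (see [14]). Ganzow and Rubin [9] showed that order-invariant MSO is stronger than MSO with modular counting (CMSO). The central questions are how much power an invariant order adds, and on which classes it adds none.

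### Previous results

**Collapse to FO.** Order-invariant FO equals FO on words and trees [3], on hollow trees [12], and on classes of bounded tree-depth [7] or shrub-depth [1].

For bounded degree, Benedikt and Segoufin [3] proved containment in MSO. Containment in FO was known for fragments: successor-invariant FO [11], two-variable logic [2], cluster logic [10] and local-order-invariant FO [1]. The full question is stated as open in [10] and, in November 2026, in [1].

**Locality.** Grohe and Schwentick [13] proved that order-invariant FO is Gaifman-local. Whether it has the stronger property of Hanf locality has remained open (see [2]).

**Collapse to CMSO.** Ganzow and Rubin ask on which classes order-invariant MSO equals CMSO. Courcelle [5] proved equality on forests. Elberfeld, Frickenschmidt and Grohe [8] proved it for bounded treewidth and for graphs excluding some $K_{3,\ell}$ as a minor. For dense graphs, Siebertz [17] recently proved the related equality of recognisability and CMSO-definability for bounded clique-width.

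### New results

Degree and distance refer to the Gaifman graph. We write $A\equiv_q B$ if $A$ and $B$ satisfy the same FO sentences of quantifier rank at most $q$.

**Theorem 1.** For every signature $\sigma$ and all $d,q$ there is $Q$ with the following property. If $A\equiv_Q B$ are $\sigma$-structures of degree at most $d$, then there are linear orders with $(A,<_A)\equiv_q(B,<_B)$.

Consequently, every FO sentence that is order-invariant on a class $\mathcal C$ of bounded degree is equivalent on $\mathcal C$ to an FO sentence without order.

For the consequence, note that $\equiv_Q$-equivalent members of $\mathcal C$ agree on each such sentence of rank $q$. There are finitely many $\equiv_Q$-classes, and each is FO-definable. By Seese's theorem [16], it also follows that each fixed order-invariant FO sentence can be evaluated in linear time on structures of bounded degree.

Let $N_r(X)$ be the set of elements at distance at most $r$ from $X$. The *$r$-type* of $x\in A$ is the isomorphism type of $(A[N_r(x)],x)$. A property is *Hanf-local* if, for some $r$, it never distinguishes two structures related by a bijection that preserves $r$-types.

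**Theorem 2.** There is an FO sentence, order-invariant on all finite structures, that defines a property which is not Hanf-local.

**Theorem 3.** Let $\mathcal C$ be a class of graphs.

1. If $\mathcal C$ excludes a topological minor, then on $\mathcal C$ order-invariant MSO equals CMSO, and order-invariant FO is contained in MSO.
2. If $\mathcal C$ is closed under subgraphs and excludes no topological minor, then order-invariant MSO is strictly stronger than CMSO on $\mathcal C$.

The three proofs are independent. We use standard facts about Ehrenfeucht–Fraïssé games [14].

## 2. Collapse on bounded degree

We split neighbourhood types into rare and frequent ones and reserve disjoint copies of the frequent ones, as in [2, 10, 11]. The new idea is to order almost all of each structure *arbitrarily*. We view this order through finitely many overlapping windows, and plant in the reserved balls a bounded imitation of what each window shows. The imitations are arranged along a word that makes the arbitrary part undetectable in all windows at once.

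Fix $\sigma$, $d$ and $q\ge1$. We may add the edge relation of the Gaifman graph to $\sigma$, since it is FO-definable. Induced substructures then have induced Gaifman graphs. Auxiliary structures may be empty.

### 2.1 An absorbing word

The *ordered sum* $S+S'$ of two ordered structures is their disjoint union with $S$ placed first. We use three standard facts, each proved by composing game strategies.

* Replacing a summand by a $\equiv_q$-equivalent one preserves the $\equiv_q$-class of a sum.
* Fix an ordered structure $S_a$ for each letter $a$. If $a_1\cdots a_i\equiv_q b_1\cdots b_j$ as words, then $S_{a_1}+\dots+S_{a_i}\equiv_q S_{b_1}+\dots+S_{b_j}$.
* On words over a finite alphabet, $\equiv_q$ is a congruence of finite index, and $u^N\equiv_q u^{N+1}$ for $N\ge2^q$.

The next lemma is a classical property of finite aperiodic monoids.

**Lemma 4.** Over every finite alphabet there is a word $w$ such that $wxw\equiv_q w$ for all words $x$.

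*Proof.* Let $w$ contain a member of every $\equiv_q$-class as a factor, and calculate modulo $\equiv_q$. Given $x$, there are $u,v$ with $w=u(wxw)v$. Iterating this identity in two ways gives
$$w=u^Nw(xwv)^N\qquad\text{and}\qquad w=(uwx)^Nwv^N .$$
For large $N$, the first identity gives $wxwv=w$ and the second gives $wv=w$. Hence $wxw=wxwv=w$. ∎

### 2.2 Labels and windows

Put
$$r=2^q,\qquad h=2r+1,\qquad s=3h.$$
Let $m$ bound the size of a ball of radius $2h$ in graphs of degree at most $d$. Let $P=\{0,\dots,h\}^m$, with the maximum metric.

A *labelling* of a structure $D$ is a map $\lambda=(\lambda_1,\dots,\lambda_m):D\to P$ such that $\|\lambda(x)-\lambda(y)\|\le1$ whenever $x,y$ are adjacent. We represent it by one unary predicate for each label.

The *window at $p\in P$* of a labelled ordered structure is the substructure induced on $\{x:\|\lambda(x)-p\|\le r\}$. It retains the labels and the order.

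**Lemma 5.** Suppose that $A$ and $B$ have labellings and linear orders $\prec$ such that, for each $p\in P$, their windows at $p$ are $\equiv_q$-equivalent. Then there are linear orders with $(A,<_A)\equiv_q(B,<_B)$.

*Proof.* Fix a linear order on $P$. In both structures, define $<$ by comparing labels first and breaking ties by $\prec$.

Duplicator maintains several auxiliary games, each on a pair of corresponding windows, and follows a winning strategy in each. Her answers therefore preserve labels.

Suppose that in round $i$ Spoiler chooses an element with label $p_i$. If $\|p_i-p_j\|\le2^{q-i}$ for some $j<i$, she continues the auxiliary game used in round $j$. Otherwise she starts a new game on the windows at $p_i$. She maintains this invariant:

> If rounds $j<i$ use different games, then $\|p_i-p_j\|>2^{q-i}$.

Indeed, if $j<j'<i$ both qualify in round $i$, then $\|p_j-p_{j'}\|\le2^{q-i+1}\le2^{q-j'}$, so they used the same game. Thus the rule is unambiguous and preserves the invariant. Every label used in a game is within $2^{q-1}+\dots+1<r$ of that game's first label, so all auxiliary moves are legal.

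At the end, elements from different games have labels at distance greater than $1$. They are distinct and nonadjacent, and their labels determine their $<$-order. Within one game, equality, all relations, the labels and $\prec$ are preserved, and hence so is $<$. Duplicator wins. ∎

### 2.3 Patches and blocks

A *patch* is a ball $(D[N_s(z)],z)$ from a structure $D$ of degree at most $d$, together with a labelling that is zero at distance exactly $s$ from $z$. Its *type* is the $s$-type of $z$. There are finitely many $s$-types, and each is FO-definable.

For a set $F$ of $s$-types, an *$F$-block* is a disjoint union of patches with types in $F$, equipped with an arbitrary linear order. The patches need not be intervals.

For a labelled ordered structure $S$ and $c\in[m]$, let $S|c$ be the substructure on the elements whose label has positive $c$-th coordinate. It retains the full labels and the order.

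There are finitely many pairs $(F,c)$ and finitely many $\equiv_q$-classes. Hence there is $n\ge1$, depending only on $\sigma,d,q$, with this property:

> **(S)** For every $F$, every $c$ and every $F$-block $S$, there is an $F$-block $S'$ with at most $n$ patches such that $S'|c\equiv_q S|c$.

### 2.4 Proof of Theorem 1

Apply Lemma 4 to the $2m$-letter alphabet $\{A,B\}\times[m]$, where $A$ and $B$ serve as symbols. Write $ww=a_1\cdots a_L$.

**Step 1: a common bounded part.** Let $g$ be the number of $s$-types, and let $b$ bound the size of balls of radius $2s$. Put $t=gLnb+1$. Let $F$ be the set of $s$-types that occur at least $t$ times in $A$.

For each $i\in[L]$ and each $\tau\in F$, choose $n$ balls of radius $s$ and type $\tau$ in $A$, and call them *reserved for $i$*. All these balls can be chosen pairwise disjoint: at most $gLn$ are needed, and each excludes at most $b$ later centres.

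Let $Z$ consist of the reserved balls and all elements whose $s$-type is not in $F$. Partition $Z$ into $Z_1,\dots,Z_L$ so that $Z_i$ contains the balls reserved for $i$. Put $C=N_s(Z)$. Since $|Z|\le gLnb+gt$, the size of $C$ is bounded in terms of $\sigma,d,q$.

The following statement is true in $A$ and is expressible with quantifier rank bounded in terms of $\sigma,d,q$:

> There is an induced copy of $A[C]$ such that the copy of $N_{s-1}(Z)$ has no neighbours outside the copy of $C$, and every element outside the copy of $Z$ has its $s$-type in $F$.

Let $Q$ be that bound, and assume $A\equiv_Q B$. Identify $C$ with such a copy in $B$. For $j\le s$, the set $N_j(Z)$ is then the same in both structures. In both, every element outside $Z$ has its $s$-type in $F$.

**Step 2: labelling and ordering the rest.** Colour each structure greedily by a map $\chi$ into $[m]$, so that distinct elements at distance at most $2h$ get different colours. A path of length at most $2h$ between elements of $N_{2h}(Z)$ lies in $C$. We can therefore colour $N_{2h}(Z)$ first, identically in $A$ and $B$.

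In each structure define
$$\lambda_c(x)=\min\Bigl\{\operatorname{dist}(x,Z),\ \max\{0,\ h-\operatorname{dist}(x,\chi^{-1}(c))\}\Bigr\}.$$
This is a labelling. It vanishes on $Z$, and on $N_h(Z)$ it is the same in $A$ and $B$. Moreover,
$$\operatorname{dist}(x,Z)\ge h\quad\Longrightarrow\quad\lambda_{\chi(x)}(x)=h.\tag{1}$$

Choose any linear orders on $A\setminus Z$ and $B\setminus Z$ that agree on $C\setminus Z$. Let $R^A$ and $R^B$ be the resulting labelled ordered structures on these two sets.

**Step 3: imitating the rest.** We claim that for $D\in\{A,B\}$ and $c\in[m]$, there is an $F$-block $S$ with $S|c\cong R^D|c$.

The universe of $R^D|c$ is the union of the sets
$$K_v=N_{h-1}(v)\setminus Z,\qquad \chi(v)=c.$$
Their centres are more than $2h$ apart, so these sets are disjoint and have no edges between them.

For each nonempty $K_v$, choose $z\in K_v$. Its $s$-type lies in $F$. For $x\in D$ and $j\in[m]$, put
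$$\mu_j(x)=\max\Bigl\{0,\ \max_{y\in K_v}\bigl(\lambda_j(y)-\operatorname{dist}(x,y)\bigr)\Bigr\}.$$
Then $\mu$ is a labelling. Since $\lambda$ is a labelling, $\mu\le\lambda$ coordinatewise, with equality on $K_v$. If $\mu(x)\ne0$, then $\operatorname{dist}(x,z)\le3(h-1)<s$. So $\mu$ makes $N_s(z)$ a patch.

For $y\in K_v$ we have $\lambda_c(y)\le h-\operatorname{dist}(y,v)$. Thus $\mu_c(x)>0$ implies $\operatorname{dist}(x,v)<h$. It also implies $\lambda_c(x)>0$, so $x\notin Z$. Hence $\mu_c$ is positive exactly on $K_v$.

Take disjoint copies of these patches, one for each nonempty $K_v$. Order their union by any extension of the given order on $\bigcup_vK_v$. This proves the claim.

By (S), we can now fix for each letter $(D,c)$ an $F$-block $S_{(D,c)}$ with at most $n$ patches such that
$$S_{(D,c)}|c\ \equiv_q\ R^D|c.\tag{2}$$

**Step 4: planting the imitations.** For each $i\in[L]$, map the patches of $S_{a_i}$ isomorphically onto distinct balls reserved for $i$, and transfer their labels. Give the other elements of $Z_i$ the label zero. Order $Z_i$ by extending the order of $S_{a_i}$. Do all this identically in $A$ and $B$.

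Outside $Z$, keep the labels and orders from Step 2. For $D\in\{A,B\}$, arrange the parts as
$$Z_1\prec\dots\prec Z_{L/2}\prec D\setminus Z\prec Z_{L/2+1}\prec\dots\prec Z_L .$$
Call the result $D^*$. Since patch labels vanish on the boundary, we have:

> **(B)** An element of $Z$ with a nonzero label has all its neighbours in its own patch.

The new labels form a labelling. The condition holds on edges inside a patch and on edges outside $Z$. On any other edge, each endpoint in $Z$ has label zero by (B). An endpoint outside $Z$ is at distance $1$ from $Z$, so all its coordinates are at most $1$.

Property (B) also gives, for every $c$,
$$D^*|c\ \cong\ S_{a_1}|c+\dots+S_{a_{L/2}}|c\ +\ R^D|c\ +\ S_{a_{L/2+1}}|c+\dots+S_{a_L}|c .$$
By (2), this is $\equiv_q$-equivalent to the sum of the structures $S_a|c$ along the word $w\,(D,c)\,w$. By Lemma 4, it is therefore equivalent to their sum along $w$, which does not depend on $D$. We conclude that
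$$A^*|c\equiv_qB^*|c\qquad\text{for every }c\in[m].\tag{3}$$

**Step 5: checking the windows.** Let $p\in P$.

If $p_c>r$ for some $c$, then the window of $D^*$ at $p$ lies in $D^*|c$ and is defined there by label predicates. The two windows are $\equiv_q$-equivalent by (3).

Otherwise, every label in the window has all coordinates at most $2r<h$. By (1), the window lies in $N_{h-1}(Z)$, where $A^*$ and $B^*$ coincide. The two windows are then identical.

Lemma 5 now gives the required orders. ∎

## 3. Failure of Hanf locality

We compare the trivial double cover of a folded cube with a twisted one. They are locally isomorphic. However, concentration of measure forces the neighbourhoods of most points to interleave in *every* linear order. A formula can use this interleaving to compare the addresses of distant points, and so follow a long cycle that detects the twist.

As in Gurevich's example, extra elements simulate second-order quantification. Here each point has its own private supply of them, so that distances stay large.

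### 3.1 The axioms

There are four sorts, given by unary predicates: *points*, *coordinates*, *tables* and *sheets*. The other symbols are a unary relation One, binary relations Own, $\lhd$, Link, Match and Lift, and a ternary relation Val. The axioms below are first-order and do not use $<$.

**(A1)** The sorts partition the universe. Every non-point has exactly one owner, which is a point. Every point owns exactly two sheets and a nonempty set of coordinates linearly ordered by $\lhd$.

Reading One along its coordinates gives each point a binary word, its *address*.

**(A2)** Link is a reflexive symmetric relation on points. For linked points $x,y$, Match restricts to an order isomorphism from the coordinates of $x$ to those of $y$.

Thus FO can compare the addresses of linked points.

**(A3)** Exactly one point has an all-zero address. For every point $x$ and each of its coordinates, exactly one point linked to $x$ has the address of $x$ with that bit flipped. Some point linked to $x$ has the complementary address.

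Flipping a given bit twice returns to the same point. Flipping all 1-bits of a point leads to the unique zero point. Hence all addresses have the same length $n$, and reversing the flips recovers a point from its address. Every address of length $n$ occurs.

We therefore identify the points with $\mathbb F_2^n$. Write $e_1,\dots,e_n$ for the unit vectors and $e_0$ for the all-ones vector.

**(A4)** Through Val, every table owned by $x$ represents a function from the coordinates of $x$ to the points linked to $x$. Every point owns a table. Changing one value of a table of $x$ to any point linked to $x$ gives a function represented by a table of $x$.

It follows that *all* such functions are represented. So FO can quantify over sets of coordinates of $x$, coded as $\{i:g(i)=x\}$. It can also quantify over functions from these coordinates to themselves, coding the value $j$ by $x+e_j$.

These quantifiers define addition and multiplication on the positions $1,\dots,n$, by the usual recursions. They also express the size of a definable set of coordinates of $x$, by a bijection with an initial segment. In particular, the parity of such a set is FO-definable, and so is the next axiom.

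**(A5)** We have $n=k^3$ for some $k\ge50$. If $x,y$ are linked and their Hamming distance is less than $k^2$, then $x$ is linked to $y+e_i$ for all $i\in[n]$.

Hence any two points at Hamming distance at most $k^2$ are linked.

Let $\Gamma$ be the FO-definable graph that joins $x$ to $x+e_i$ for $0\le i\le n$.

**(A6)** Lift is a symmetric relation on sheets. It consists of one perfect matching between the sheets of $x$ and those of $y$ for each edge $xy$ of $\Gamma$. Every Lift-walk of length four whose ends have the same owner is closed.

Let $T_i$ send each sheet of each point $x$ to its partner over $x+e_i$. The maps $T_0,\dots,T_n$ are involutions, and they commute by (A6). Their product $T$ preserves owners and commutes with every $T_i$. Since $\Gamma$ is connected, $T$ either fixes all sheets or swaps the two sheets of every point. In the second case, call the model *twisted*.

We will show that being a twisted model of (A1)–(A6) is definable in order-invariant FO.

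### 3.2 Every order interleaves neighbourhoods

For a point $z$, put $z^0=z$ and $z^i=z+e_1+\dots+e_i$. Then $z^0,z^1,\dots,z^n,z^0$ is a cycle in $\Gamma$.

**Lemma 6.** For every linear order on the points of a model, there are a point $z$ and intervals $J_1<\dots<J_{2n}$ such that each of $z^0,\dots,z^n$ is linked to a point in every $J_j$.

*Proof.* McDiarmid's inequality [15] says the following. If a real function $f$ on the uniform cube changes by at most $1$ when one bit is flipped, then for $u\ge0$ each of the events $f\ge\mathbb Ef+u$ and $f\le\mathbb Ef-u$ has probability at most $e^{-2u^2/n}$.

Let $J$ be a set of density $\alpha>0$, let $f$ be the Hamming distance to $J$, and let $a=\mathbb Ef$. Put $\beta=\Pr[f>k^2]$. Then
$$\alpha\beta\le\exp\Bigl(-\frac{2a^2+2\max(0,k^2-a)^2}{n}\Bigr)\le e^{-k^4/n}=e^{-k}.$$

Split the points into $2n$ consecutive intervals, each of density at least $1/(4n)$. Call a point *bad* if some interval contains no point linked to it. The bad points have density at most $2n\cdot4n\,e^{-k}$.

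For uniformly random $z$, each $z^i$ is uniform. Since $k\ge50$, the probability that some $z^i$ is bad is at most
$$8n^2(n+1)e^{-k}\le16k^9e^{-k}<1 .$$
So a suitable $z$ exists. ∎

### 3.3 The sentence

Consider a model with an arbitrary linear order $<$. A *frame* is a pair $(z,f)$, where $z$ is a point and $f$ is a table of $z$ with $f(1)<\dots<f(n)$. Relative to a frame, make the following first-order definitions.

* For a point $y$, let $\operatorname{cell}(y)$ be the last coordinate $c$ of $z$ with $f(c)\le y$, if there is one.
* A table $g$ of a point $x$ is *calibrated* if $c\mapsto\operatorname{cell}(g(c))$ is a total, strictly increasing map from the coordinates of $x$ to those of $z$.
* A point is *synchronised* if it owns a calibrated table.

Both coordinate sets have $n$ elements. A calibrated table therefore defines their unique order isomorphism, however far apart $x$ and $z$ are.

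Let $\pi(z,f,c,x)$ say that $x$ has a calibrated table, and that under this isomorphism the addresses of $x$ and $z$ differ exactly in the coordinates up to and including $c$. This is an FO formula. If $c$ is the $i$-th coordinate of $z$, it holds exactly when $x=z^i$ and $x$ is synchronised.

Call the frame *usable* if for every coordinate $c$ of $z$ there is $x$ with $\pi(z,f,c,x)$.

A usable frame exists for every order. Take $z$ from Lemma 6, and a table $f$ of $z$ with $f(j)\in J_{2j-1}$ for all $j$. Every point of $J_{2j}$ has cell $j$. Every $z^i$ owns a table $g$ with $g(j)\in J_{2j}$ for all $j$, and this table is calibrated.

Call an edge of $\Gamma$ *crossed* if Lift joins the $<$-smaller sheet at one end to the $<$-larger sheet at the other. For every $z$, the model is twisted exactly when the cycle $z^0,\dots,z^n,z^0$ has an odd number of crossed edges.

For a usable frame, $\pi$ lets us define
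$$\{\,i\in[n]: z^{i-1}z^i\text{ is crossed}\,\}$$
as a set of coordinates of $z$. Its parity is FO-definable by (A4), and the closing edge $z^nz^0$ can be tested directly. So the following is an FO sentence $\varphi$:

> (A1)–(A6) hold, and there is a usable frame whose cycle has an odd number of crossed edges.

For every finite structure and every order, $\varphi$ holds exactly when the structure is a twisted model. Hence $\varphi$ is order-invariant.

### 3.4 Two locally isomorphic models

Given $r$, choose $k\ge\max(50,2r+1)$ and put $n=k^3$. For $\tau\in\mathbb F_2$, define $M_\tau$ as follows.

* The points are $\mathbb F_2^n$. Two points are linked exactly when their Hamming distance is at most $k^2$ or equals $n$.
* Each point has $n$ coordinates spelling its address, and one table for each function in (A4). The relations $\lhd$, Match and Val contain only the required tuples.
* The sheets of $x$ are $(x,0)$ and $(x,1)$. Lift joins $(x,b)$ to $(x+e_i,b)$ for $i\in[n]$, and to $(x+e_0,b+\tau)$.

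Since $n>3$, a closed walk of length four in $\Gamma$ uses $e_0$ an even number of times. So both structures satisfy the axioms, and only $M_1$ is twisted. They have the same universe.

Regard each point as its own owner. Adjacent elements have linked owners. Fix an element $a$ with owner $x$, and let $U$ be the Hamming ball of radius $rk^2$ around $x$. In either structure, every element of $N_r(a)$ has its owner in $U\cup(U+e_0)$.

The Hamming distance between $U$ and $U+e_0$ is at least $n-2rk^2>1$. Within their union, the edges of $\Gamma$ between the two sets are therefore exactly the $e_0$-edges.

Swap the two sheets of every point in $U+e_0$ and fix all other elements. This is an isomorphism between the substructures of $M_0$ and $M_1$ on the elements with owners in $U\cup(U+e_0)$, and it fixes $a$. Thus $a$ has the same $r$-type in both structures.

The identity is therefore a bijection preserving $r$-types, while $\varphi$ distinguishes $M_0$ from $M_1$. Since $r$ was arbitrary, Theorem 2 follows. ∎

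## 4. The dichotomy for MSO

We use the following published results.

* **Lifting** [8, Theorems 3.1 and 3.2]. Suppose an MSO transduction equips each graph of $\mathcal C$ with a tree decomposition of bounded adhesion and a linear order on each bag. Then, on $\mathcal C$, order-invariant MSO equals CMSO, and order-invariant FO is contained in MSO.
* **Edge sets** [6]. On graphs whose subgraphs have uniformly bounded average degree, an MSO transduction produces the incidence graph. Transductions may therefore guess edge sets. By Mader's theorem, this applies to every class excluding a topological minor.
* **Cliquey grids** [9]. Let $G_{k\ell}$ be $[k]\times[\ell]$ with the relations "same row" and "same column". On these structures, $k\mid\ell$ is definable in order-invariant MSO. For each CMSO sentence there is $p\ge1$ such that, for every $k>1$, its truth in $G_{k\ell}$ is eventually periodic in $\ell$ with period $p$.

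### Proof of Theorem 3(1)

Suppose that $G$ contains no subdivision of $K_t$, where $t\ge2$. Guess a depth-first spanning forest, so that every edge joins an ancestor to a descendant. Such forests are also used to define orders in [4].

Let $D_v$ be the set of descendants of $v$, including $v$. Let $\partial_v$ be the set of neighbours of $D_v$ outside $D_v$. It consists of proper ancestors of $v$. Call $v$ *light* if $|\partial_v|<t$, and *heavy* otherwise. Roots are light.

Fewer than $\binom t2$ heavy siblings can share the same set $\partial_v$. Otherwise we could choose $t$ vertices of that set and join each pair through a different connected set $D_v$, obtaining a subdivision of $K_t$.

Guess a colouring with $\binom t2$ colours that distinguishes heavy siblings with equal sets $\partial_v$. For the children of a vertex $u$, these sets are subsets of the path from the root to $u$. Comparing them lexicographically, with ties broken by colour, orders the heavy children of $u$ in MSO.

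For light $v$, let $B_v$ be the set of vertices whose nearest light ancestor, possibly the vertex itself, is $v$. This is a subtree whose vertices other than $v$ are heavy. Its preorder traversal is therefore MSO-definable. Give $v$ the bag $\partial_v\cup B_v$, listing $\partial_v$ in ancestor order and then $B_v$ in preorder.

The parent of a light vertex in the decomposition is its nearest light proper ancestor. Attach the roots of the forest to one extra node with an empty bag.

An edge whose lower endpoint is in $B_v$ lies in the bag of $v$. If $v$ is the parent of $w$, their bags intersect exactly in $\partial_w$. Every vertex lies in exactly one set $B_v$, and whenever it occurs in another bag it also occurs in that bag's parent. So this is a tree decomposition of adhesion less than $t$.

All guesses can be verified in MSO, and the lifting theorems apply. ∎

### Proof of Theorem 3(2)

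Call a subdivision *proper* if every edge is subdivided at least once. Let $\mathcal L$ consist of the proper subdivisions of $K_{k,\ell}$ with $k,\ell\ge3$ and $k\mid\ell$.

This class is definable in order-invariant MSO. Guess the two sides and verify that the graph is a proper subdivision. Represent each subdivided edge by its internal vertex adjacent to the first side. This interprets $G_{k\ell}$, to which we apply the sentence from [9].

Suppose that a CMSO sentence $\psi$ defines $\mathcal L$ on $\mathcal C$. For the quantifier rank and moduli of $\psi$, paths with two named endpoints have finitely many CMSO types.

The class $\mathcal C$ contains a proper subdivision of every complete bipartite graph. Colour each subdivided edge by its type. The bipartite Ramsey theorem, closure under subgraphs and the pigeonhole principle give one type $\theta$ such that, for all $k,\ell$, the class $\mathcal C$ contains a proper subdivision of $K_{k,\ell}$ in which every path has type $\theta$.

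Replace these paths, one at a time, by a fixed path of type $\theta$. Each replacement preserves the truth of $\psi$: Duplicator uses her winning strategy on the path and the identity elsewhere. For $3\le k\le\ell$, the resulting graph $H_{k\ell}$ thus satisfies $\psi$ exactly when $k\mid\ell$.

An MSO transduction produces $H_{k\ell}$ from $G_{k\ell}$. It copies each cell a fixed number of times to form a path, and uses further copies of one chosen row and one chosen column as branch vertices. Translating $\psi$ backwards gives a CMSO sentence that expresses $k\mid\ell$ in $G_{k\ell}$ for $3\le k\le\ell$.

Let $p$ be the period of this sentence. For $k>\max(p,2)$, divisibility by $k$ is not eventually periodic with period $p$. This is a contradiction. Since CMSO is always contained in order-invariant MSO [9], the inclusion is strict on $\mathcal C$. ∎

## 5. Remaining questions

The constant $n$ in (S) comes from a finiteness argument, so our proof of Theorem 1 does not give a computable translation into FO. We do not know whether one exists. We also leave open whether order-invariant FO collapses to FO on classes of bounded treewidth.
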